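\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Psb}{\mathbb{P}^{\mathrm{sb}}}
\newcommand{\Esb}{\mathbb{E}^{\mathrm{sb}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Planar super-Brownian motion with polynomial density dependence}
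\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct planar super-Brownian motions in which the growth rate of an individual is a polynomial, of arbitrary degree, in the population density at its own location. This gives a meaning in dimension two to reaction-diffusion equations with branching noise, such as the cubic equation of tricritical directed percolation, whose states are singular measures. We first replace the density by a local average, and its powers by renormalized polynomials. We then compare successive regularizations in Hellinger distance along a time grid, and show that their finite-dimensional laws converge in total variation at a polynomial rate. The limit is a continuous Markov process which does not depend on the mollifier, solves the renormalized martingale problem, and determines the polynomial.
\end{abstract}

\tableofcontents

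\section{Introduction and main results}

\subsection{Super-Brownian motion and its clusters}\label{sec:sbm}

Super-Brownian motion describes a continuum of individuals who diffuse and reproduce independently of each other. To define it, let $\M$ be the space of finite Borel measures on $\R^2$, with the weak topology. We write $\nu(\phi)=\int\phi\,\dd\nu$ and $|\nu|=\nu(1)$, and denote by $p_t$ the transition density of standard planar Brownian motion. Let $X$ be the canonical process on $\Omega=C(\R_+,\M)$ and $(\F_t)$ its filtration.

Given a Borel function $\beta$ on $\M\times\R^2$, a law on $\Omega$ solves the \emph{martingale problem with growth rate $\beta$}, started at $\nu$, if $X_0=\nu$ and, for all $\phi\in C_b^2(\R^2)$,
\begin{equation}\label{MP}
M_t(\phi):=X_t(\phi)-\nu(\phi)-\int_0^tX_s\big(\tfrac12\Delta\phi+\beta(X_s,\cdot)\phi\big)\,\dd s
\end{equation}
is a continuous local martingale with $\langle M(\phi)\rangle_t=2\int_0^tX_s(\phi^2)\,\dd s$. As usual, $M$ extends to a martingale measure and \eqref{MP} extends to smooth time-dependent test functions. Super-Brownian motion is the unique solution for $\beta=0$, and we denote its law by $\Psb_\nu$. We will use the following classical facts, for which we refer to \cite{Per}.

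\begin{itemize}
\item[i)] \emph{Laplace functional.} For bounded continuous $f\ge0$ one has $\Esb_\nu e^{-X_t(f)}=e^{-\nu(v_t)}$, where $\partial_tv=\frac12\Delta v-v^2$ and $v_0=f$.

\item[ii)] \emph{Clusters.} There are finite kernels $\mathbf R_t(x,\dd\eta)$ on $\M\setminus\{0\}$ such that $v_t(x)=\int(1-e^{-\eta(f)})\mathbf R_t(x,\dd\eta)$. Under $\Psb_\nu$, $X_t$ is distributed as the sum of the atoms of a Poisson measure of intensity $\int\nu(\dd x)\mathbf R_t(x,\cdot)$. Moreover,
\begin{equation}\label{cluster}
\int\mathbf R_t(x,\dd\eta)=\frac1t,\qquad\int|\eta|\,\mathbf R_t(x,\dd\eta)=1,\qquad\int|\eta|^2\,\mathbf R_t(x,\dd\eta)=2t.
\end{equation}

\item[iii)] \emph{Palm formula.} For $t>0$, differentiation of i) shows that the measure $\Esb_\nu[X_t(\dd x)\I_{\{X_t\in\dd\omega\}}]$ can be written $\dd x\,\Pi_x(\dd\omega)$, where
\begin{equation}\label{palm}
\int e^{-\omega(f)}\,\Pi_x(\dd\omega)=\nu(w_t)\,e^{-\nu(v_t)},\qquad\partial_tw=\tfrac12\Delta w-2vw,\quad w_0=\delta_x.
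\end{equation}

\item[iv)] \emph{Dawson's Girsanov theorem} (\cite{Daw}, \cite[Section IV.1]{Per}). If $\beta$ is bounded, then \eqref{MP} has a unique solution. It is Markov, and its density on $\F_t$ with respect to $\Psb_\nu$ is
\begin{equation}\label{girsanov}
Z_t=\exp\big(I_t-\tfrac12\langle I\rangle_t\big),\qquad I_t=\frac12\int_0^t\!\!\int\beta(X_s,x)\,M(\dd s,\dd x).
\end{equation}

\item[v)] \emph{Support.} If $\nu$ has compact support and $t>0$, then $X_t$ is $\Psb_\nu$-a.s.\ compactly supported and singular with respect to Lebesgue measure.
\end{itemize}

\subsection{Branching populations with local density dependence}

In a locally regulated population, the growth rate of an individual depends on the density $u$ of the population around it. If this dependence is given by a function $P$, one is formally led to the equation
\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+u\,P(u)+\sqrt{2u}\;\xi,
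\end{equation}
where $\xi$ is a space-time white noise. We {\bf assume throughout} that
\[
\mbox{\bf (H)}\qquad P(u)=\sum_{j=0}^ka_ju^j\quad\mbox{with }k\ge1\mbox{ and }a_k<0.
\]
The case $k=1$ is logistic competition. We are mainly interested in $k\ge2$, which allows individuals to cooperate at low density and to compete at high density. For $k=2$, \eqref{spde} is the basic stochastic model of the Allee effect. In statistical physics it is the Langevin equation of tricritical directed percolation, and the plane is the only integer dimension above one in which it lies below its upper critical dimension three; see \cite{OK,JT,Lub}.

On the line, super-Brownian motion has a continuous density, and \eqref{spde} can be handled by Girsanov's theorem. In the plane there is no density, so that the term $uP(u)$ has no meaning. The aim of this work is to construct the process \eqref{spde} in the plane, for every polynomial satisfying {\bf (H)}.

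The initial state should not be more concentrated than super-Brownian motion itself. For $\delta>0$ we set
\[
\|\nu\|_\delta:=|\nu|+\sup_{x\in\R^2}(p_{\delta^2}*\nu)(x),
\]
which is continuous in $\nu$ and non-increasing in $\delta$.

\begin{definition}
A measure $\mu\in\M$ is \emph{tame} if it has compact support and, for some constant $C$, one has $\|\mu\|_\delta\le C\log^C(1/\delta)$ for all $\delta\le1/3$.
\end{definition}

For instance, any measure with a bounded and compactly supported density is tame.

\subsection{Renormalized powers of the density}\label{sec:powers}

A \emph{mollifier} is a continuous, compactly supported probability density $\rho$ on $\R^2$ with $\rho(0)>0$. We write $\rho_\eps(x)=\eps^{-2}\rho(x/\eps)$. Given a kernel $g=\rho_\eps$, the local density of $\nu$ at $x$ is
\[
u^g(\nu,x):=\int g(y-x)\,\nu(\dd y).
\]
A typical individual is surrounded by its close relatives, and therefore sees a local density of order $\log(1/\eps)$. Their contribution has to be removed from each power of $u^g$, and \eqref{palm} indicates how to do so.

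Let $z(\zeta)=\zeta+\sum_{n\ge2}z_n\zeta^n$ and $\alpha(\zeta)=1+\sum_{n\ge1}\alpha_n\zeta^n$ be formal power series. Let $V=\sum_{n\ge1}V_n\zeta^n$ and $W=\sum_{n\ge0}W_n\zeta^n$ solve, order by order and in mild form,
\begin{equation}\label{VW}
\begin{aligned}
\partial_tV&=\tfrac12\Delta V+V^2,&\qquad V(0)&=z(\zeta)\,g,\\
\partial_tW&=\tfrac12\Delta W+2VW,&\qquad W(0)&=\alpha(\zeta)\,\delta_0.
\end{aligned}
\end{equation}
The system is triangular, and $z_n$ and $\alpha_n$ enter $V_n$ and $W_n$ through the terms $z_n\,p_t*g$ and $\alpha_n\,p_t$ respectively. Hence there is exactly one choice of $z$ and $\alpha$ such that
\begin{equation}\label{normalization}
\int V(1,y)\,\dd y=\zeta\qquad\mbox{and}\qquad\int W(1,y)\,\dd y=1.
\end{equation}

\begin{definition}
With this choice, the \emph{renormalized powers} $Q^g_j$ and the \emph{renormalized growth rate} $b^g$ are defined by
\[
\sum_{j\ge0}Q_j^g(u)\frac{\zeta^j}{j!}=\alpha(\zeta)\,e^{z(\zeta)u},\qquad b^g(\nu,x)=\sum_{j=0}^ka_j\,Q_j^g\big(u^g(\nu,x)\big).
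\]
\end{definition}

Each $Q^g_j$ is a monic polynomial of degree $j$. The normalization \eqref{normalization} means that, for super-Brownian motion started from $\lambda$ times Lebesgue measure, $Q_j^g(u^g(X_1,x))X_1(\dd x)$ has mean $\lambda^{j+1}\dd x$. As an illustration, which is not needed in the proofs, one finds with $c_\eps=\frac1{2\pi}\log(1/\eps)$ that
\[
Q_1^g(u)=u-2c_\eps+O(1),\qquad Q_2^g(u)=u^2-(6c_\eps+O(1))\,u+6c_\eps^2+O(c_\eps).
\]

\begin{proposition}\label{prop:reg}
For each $\nu\in\M$, the martingale problem with growth rate $b^g$ has a unique solution $\P^g_\nu$. It is Markov, and it is absolutely continuous with respect to $\Psb_\nu$ on each $\F_t$.
\end{proposition}

When $g=\rho_\eps$ and the mollifier is fixed, we write $b^\eps$ and $\P^\eps_\nu$.

\subsection{Main results}

Our first result says that the regularization can be removed.

\begin{theorem}\label{thm1}
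Assume {\bf (H)} and let $\mu$ be tame. As $\eps\to0$, $\P^\eps_\mu$ converges weakly on $\Omega$ to a law $\P_\mu$ which does not depend on the mollifier. Moreover:
\begin{itemize}
\item[i)] There is $\gamma>0$, depending only on $k$, with the following property. For all $T$ and $m$ there is $C<\infty$ such that, for all $\eps\le1/3$ and $t_1,\dots,t_m\in[0,T]$, the laws of $(X_{t_1},\dots,X_{t_m})$ under $\P^\eps_\mu$ and $\P_\mu$ are at total variation distance at most $C\eps^\gamma$.
\item[ii)] The finite-dimensional laws of $\P_\mu$ are absolutely continuous with respect to those of $\Psb_\mu$.
\item[iii)] For each $t$, $X_t$ is $\P_\mu$-a.s.\ tame, and the laws $\P_\mu$ form a Markov family on the set of tame measures.
\end{itemize}
\end{theorem}

By ii), the limit has every almost sure fixed-time property of super-Brownian motion. In particular it is a singular measure, with the exact Hausdorff measure description of \cite{LGP}. The next theorem shows that it nevertheless solves \eqref{spde}, in the renormalized sense. For bounded continuous $\phi$, define
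\[
A^g_t(\phi):=\int_0^tX_s\big(\phi\,b^g(X_s,\cdot)\big)\,\dd s.
\]

\begin{theorem}\label{thm2}
Assume {\bf (H)}, and let $\mu$ be tame and $\phi\in C_b^2(\R^2)$. For each $t$, the variable $A_t^{\rho_\delta}(\phi)$ converges in $L^4(\P_\mu)$, as $\delta\to0$, to a limit $A_t(\phi)$ which does not depend on the mollifier. The process $A(\phi)$ has a continuous version with zero quadratic variation, and
\[
X_t(\phi)-\mu(\phi)-\int_0^tX_s(\tfrac12\Delta\phi)\,\dd s-A_t(\phi)
\]
is a continuous $\P_\mu$-martingale with quadratic variation $2\int_0^tX_s(\phi^2)\,\dd s$.
\end{theorem}

Finally, no term of the interaction is lost in the limit.

\begin{theorem}\label{thm3}
Under {\bf (H)}, the family $(\P_\mu)$ does not have the branching property. Two different polynomials satisfying {\bf (H)} give different families: for some tame $\mu$ and some $t>0$, the two laws of $|X_t|$ differ.
\end{theorem}

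\subsection{Organization of the paper}

In Section {\bf \ref{sec:reg}} we collect the basic properties of the regularized processes. The two important ones are that renormalized rates at neighboring scales have nearly the same mean under the Palm measure of super-Brownian motion, and that local densities stay polylogarithmic in $1/\eps$.

In Section {\bf \ref{sec:limit}} we state two consistency results, one for the transition kernels and one for the drifts, and deduce the three theorems from them. These two results are proved in Sections {\bf \ref{sec:kernels}} and {\bf \ref{sec:drifts}}. The Appendix contains the proofs of two analytic estimates.

\subsection{Discussion of related results}

In dimension one, the logistic case of \eqref{spde} was studied by Mueller and Tribe \cite{MT}, and much rougher drifts can now be treated; see \cite{MW} and the references there. In higher dimensions, Etheridge \cite{Eth} considered competition through a fixed kernel. Durrett and Perkins \cite{DP} showed that, under their scaling of the long range contact process, the competition between relatives leaves only a constant growth rate.

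Point interactions in dimensions two and three were introduced by Evans and Perkins \cite{EP94,EP98}; see also \cite{Myt}. There, two \emph{different} species kill each other through their collision local time, which is finite without renormalization. For a single species, Rosen \cite{Ros} constructed a renormalized self-collision local time. This is a quadratic functional of the type of $A(\phi)$ with $k=1$, but it is evaluated along the non-interacting process and does not act on the dynamics. Our higher counterterms are in the spirit of those found by Dynkin \cite{Dyn} for multiple self-intersections of planar Brownian motion. We know of no published construction of a solution to \eqref{spde} in the plane.

Two features of logistic competition are lost when $k\ge2$. The first is the self-duality of the equation (see \cite{HT} for the line). The second is quantitative. The supremum of $b^\eps$ is of order $\log^k(1/\eps)$, so a Gronwall argument comparing two regularizations loses a factor $\exp(Ct\log^k(1/\eps))$. For $k=1$ this is a small power of $1/\eps$ over short times, whereas for $k\ge2$ it exceeds every power. The comparison made below involves no such factor.

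Theorem \ref{thm1} is an analogue, for branching noise, of the construction of the dynamical $P(\Phi)_2$ model by Da Prato and Debussche \cite{DPD}. Their method subtracts the solution of the linear equation, which is not available here because the noise is multiplicative and degenerate. We rely instead on the fact that a rapidly oscillating drift has little effect on the law at a fixed time, even if it has a large effect on the law of the path. For equations with additive noise, this fact underlies the time-shifted Girsanov method of Mattingly, Romito and Su \cite{MRS}; see also \cite{HKN}. The covariance formula in Lemma \ref{lem:D} is a simple case of the stochastic integral representations of Evans and Perkins \cite{EP95}.

We point out two limitations. We identify $\P_\mu$ as the common limit of the regularizations, and we do not claim that it is the only law with the properties listed in Theorem \ref{thm2}. Also, we do not study its long-time behavior.

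\section{The regularized processes}\label{sec:reg}

From now on we fix $P$, a tame measure $\mu$, a horizon $T\ge1$ and two mollifiers $\rho$ and $\tilde\rho$. The scales $\eps$ and $\delta$ lie in $(0,1/3]$, and we write $\ell_\eps=\log(1/\eps)\ge1$. Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on the fixed data and on the orders of the moments and coefficients considered, but never on the scales. We denote by $L_\eps$ any quantity of the form $C\ell_\eps^C$, and we drop the index from $L$ and $\ell$ when the scale is clear.

The kernels at scale $\eps$ are the elements of
\[
\K_\eps:=\{\rho_{\eps'},\ \tilde\rho_{\eps'}\ :\ \eps/2\le\eps'\le\eps\}.
\]
Every $g\in\K_\eps$ satisfies
\begin{equation}\label{kernel}
c\,\eps^{-2}\,\I_{\{|x|\le c\eps\}}\le g(x)\le C\,p_{\eps^2}(x).
\end{equation}

\subsection{Basic properties of the renormalized rates}

The following estimate is proved in Appendix \ref{app:VW}.

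\begin{lemma}\label{lem:VW}
Let $g,\tilde g\in\K_\eps$, and let $(V,W)$ and $(\tilde V,\tilde W)$ be the corresponding solutions of \eqref{VW}--\eqref{normalization}. For each $n$ and all $t\in(0,1]$, one has $|z_n|+|\alpha_n|\le L$ and
\[
t\|V_n(t)\|_\infty+\|W_n(t)\|_1\le L,\qquad t\|V_n(t)-\tilde V_n(t)\|_\infty+\|W_n(t)-\tilde W_n(t)\|_1\le\frac{L\eps}{\sqrt t}.
\]
\end{lemma}

Thus $\sum_ja_jQ_j^g$ has leading coefficient $a_k<0$, and its other coefficients are bounded by $L$. Setting $\theta=|a_k|/2$, we deduce that for $g\in\K_\eps$,
\begin{equation}\label{bbounds}
b^g\le L-\theta u^g,\qquad|b^g|\le L(1+u^g)^k,\qquad u^g(\nu,\cdot)\le C\|\nu\|_\eps\le C\eps^{-2}|\nu|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
The rates $b^g\I_{\{|\nu|<n\}}$ are bounded. By \eqref{girsanov}, the corresponding laws are consistent up to the first time $|X|$ reaches $n$. All these rates are at most $L$, so $e^{-Lt}|X_t|$ is a supermartingale, and the level $n$ is reached before time $t$ with probability at most $|\nu|e^{Lt}/n$. Hence the laws converge in total variation on each $\F_t$. The limit solves the martingale problem, and it inherits the Markov property and absolute continuity. Any other solution agrees with it up to the same hitting times, which gives uniqueness.
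\end{proof}

\begin{lemma}[{\bf Palm means}]\label{lem:palm}
Let $\nu\in\M$, $t\in(0,1]$, and let $\phi$ be bounded and Borel. Denoting by $[\zeta^j]$ the coefficient of $\zeta^j$, we have
\begin{equation}\label{palmQ}
\Esb_\nu X_t\big(\phi\,Q_j^g(u^g(X_t,\cdot))\big)=j!\int\phi(x)\,[\zeta^j]\Big\{\nu\big(W(t,\cdot-x)\big)\,e^{\nu(V(t,\cdot-x))}\Big\}\,\dd x.
\end{equation}
If $g,\tilde g\in\K_\eps$, then
\begin{equation}\label{palmdiff}
\big|\Esb_\nu X_t\big(\phi\,(b^g-b^{\tilde g})(X_t,\cdot)\big)\big|\le L\,\eps\,t^{-k-1/2}\,(1+|\nu|)^{k+1}\,\|\phi\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{palm} with $f=-z\,g(\cdot-x)$ and $z\le0$. Since $g$ is bounded, the Duhamel series of $v$ and $w$ in powers of $z$ converge for small $|z|$. The moments of $u^g(\omega,x)$ under $\Pi_x$ are therefore obtained by identifying coefficients. Substituting $z=z(\zeta)$ and multiplying by $\alpha(\zeta)$ turns $(-v,w)$ into the translate of $(V,W)$ by $x$. This gives \eqref{palmQ}.

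For $j\le k$, the coefficient in \eqref{palmQ} is a fixed linear combination of products
\[
\nu\big(W_{n_0}(t,\cdot-x)\big)\prod_{i=1}^m\nu\big(V_{n_i}(t,\cdot-x)\big),\qquad m\le k.
\]
By Lemma \ref{lem:VW}, the first factor has norm at most $L|\nu|$ in $L^1(\dd x)$, and each of the others is bounded by $L|\nu|/t$. Replacing any one factor by its difference with the factor for $\tilde g$ improves its bound by $\eps/\sqrt t$. We get \eqref{palmdiff} by changing the factors one at a time.
\end{proof}

\subsection{A priori bounds}

Over short times, local densities can be controlled using only an upper bound on the growth rate. The proof of the next lemma is given in Appendix \ref{app:local}.

\begin{lemma}\label{lem:local}
Let $X$ solve \eqref{MP}, started at $\nu$, with a growth rate $\beta\le K$, where $K\ge1$. Let $0<t\le1/K$ and $n_0=\sup_x(p_{t+\delta^2}*\nu)(x)$. For all $\lambda\ge1$, outside an event of probability at most $C\delta^{-2}|\nu|e^{-\lambda}$,
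\[
\sup_x\,(p_{\delta^2}*X_s)(x)\le C\ell_\delta\,(n_0+\lambda)\qquad\mbox{for all }s\in[(t-\delta^2)^+,t].
\]
\end{lemma}

\begin{proposition}[{\bf Polylogarithmic bounds}]\label{prop:apriori}
There are constants $C_0$ and $q$ such that $\Lambda_\delta:=C_0\ell_\delta^q$ satisfies $\|\mu\|_\delta\le\Lambda_\delta$ for all $\delta$ and, for all $\delta\le\eps$ and $g\in\K_\eps$,
\[
\P^g_\mu\Big(\sup_{t\le T}\|X_t\|_\delta>\Lambda_\delta\Big)\le Ce^{-\ell_\delta^2}.
\]
\end{proposition}

\begin{proof}
We write $\ell=\ell_\delta$ and $L=L_\delta$, and we may assume that $\delta$ is small. Since $\ell_\eps\le\ell$, by \eqref{bbounds} we can fix $K\ge1$ of the form $C\ell^C$ such that $b^g\le K-\theta u^g$.

We first bound the total mass. Let $\mu$ be supported in $B(0,R_0)$, with $R_0\ge1$. Set $R=R_0+\sqrt{2T(KT+\ell^2)}$ and $B=B(0,R)$. Testing \eqref{MP} against $e^{K(t-s)}p_{t-s}*f$ gives $\E^g_\mu X_t(f)\le e^{Kt}\mu(p_t*f)$ for $f\ge0$. Hence $\E^g_\mu X_t(B^c)\le|\mu|e^{-\ell^2}$ for $t\le T$, and
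\begin{equation}\label{outside}
\P^g_\mu\Big(\int_0^TX_t(B^c)\,\dd t>1\Big)\le Ce^{-\ell^2}.
\end{equation}
Cover $B$ by at most $CR^2\eps^{-2}$ disjoint squares $S$ of diameter less than $c\eps$. By \eqref{kernel} and the Cauchy--Schwarz inequality, every $\nu\in\M$ satisfies
\[
\nu\big(u^g(\nu,\cdot)\big)\ge c\,\eps^{-2}\sum_S\nu(S)^2\ge c\,R^{-2}\nu(B)^2.
\]
Maximizing over the value of $\nu(B)$, we obtain
\[
\nu\big(b^g(\nu,\cdot)+1\big)\le(K+1)\,\nu(B^c)+CK^2R^2=:\Gamma(\nu).
\]
It\^o's formula now shows that $\exp\big(|X_t|-\int_0^t\Gamma(X_s)\,\dd s\big)$ is a supermartingale. By the maximal inequality and \eqref{outside}, we have $\sup_{t\le T}|X_t|\le L$ outside an event of probability $Ce^{-\ell^2}$.

We next bound the local density. Cover $[0,T]$ by at most $C\delta^{-2}$ intervals $[t_i-\delta^2,t_i]$, where $t_i=i\delta^2$, and note that $\delta^2\le1/K$. If $t_i\le1/K$, we apply Lemma \ref{lem:local} from time $0$, and then $n_0\le\|\mu\|_\delta\le L$. Otherwise we apply it, by the Markov property, from time $s_i=t_i-1/K\le T$ with $t=1/K$. In that case $n_0\le K|X_{s_i}|$, which is at most $L$ on the $\F_{s_i}$-measurable event $\{|X_{s_i}|\le L\}$. Taking $\lambda=2\ell^2$, the exceptional probabilities add up to at most $L\delta^{-4}e^{-2\ell^2}\le Ce^{-\ell^2}$.
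\end{proof}

\subsection{Truncated rates}

Fix $\eps$ and write $\Lambda=\Lambda_\eps$. If $\|\nu\|_\eps\le\Lambda$ and $s\le1$, then $\Esb_\nu e^{|X_s|/2}\le e^{|\nu|}$ by the Laplace functional. Together with Lemma \ref{lem:local}, applied with $K=1$ and $\lambda=2\ell^2$, this shows that
\begin{equation}\label{freetail}
\Esb_\nu(1+|X_s|)^p\le L\qquad\mbox{and}\qquad\Psb_\nu\big(\|X_s\|_\eps>\bar\Lambda\big)\le Ce^{-\ell^2}
\end{equation}
for each fixed $p$, where $\bar\Lambda:=C_1\ell(\Lambda+\ell^2)>\Lambda$ and $C_1$ is a large constant. For $g\in\K_\eps$, we introduce the truncated rate
\[
\bar b^g(\nu,x):=b^g(\nu,x)\,\I_{\{\|\nu\|_\eps\le\bar\Lambda\}}.
\]
By \eqref{bbounds}, for every $\nu\in\M$,
\begin{equation}\label{barb}
|\bar b^g|\le L\qquad\mbox{and}\qquad\nu\big(|\bar b^g(\nu,\cdot)|+\bar b^g(\nu,\cdot)^2\big)\le L.
\end{equation}
We denote by $\bar\P^g_\nu$ the solution of \eqref{MP} with this rate, and by $Z^g$ and $I^g$ the corresponding processes in \eqref{girsanov}.

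\begin{lemma}\label{lem:trunc}
Let $g\in\K_\eps$.
\begin{itemize}
\item[i)] The laws $\P^g_\mu$ and $\bar\P^g_\mu$ on $\F_T$ coincide on the event $\{\sup_{t\le T}\|X_t\|_\eps\le\Lambda\}$, which has probability at least $1-Ce^{-\ell^2}$ under both.
\item[ii)] If $\|\nu\|_\eps\le\Lambda$ and $s\le1$, then $\Esb_\nu X_s\big(|b^g-\bar b^g|(X_s,\cdot)\big)\le C\eps$.
\item[iii)] Fix $c_0>0$. For all $\nu$ and all $s\le\eps^{c_0}$,
\[
\Esb_\nu(Z^g_s-1)^2\le Ls,\qquad\Esb_\nu(Z^g_s-1-I^g_s)^2\le Ls^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}
The two rates agree on the open set $\{\|\nu\|_\eps<\bar\Lambda\}$, so the two laws agree until $X$ leaves this set. Part i) then follows from Proposition \ref{prop:apriori}. By \eqref{bbounds}, \eqref{freetail} and the Cauchy--Schwarz inequality, the expectation in ii) is at most $L\eps^{-2k}e^{-\ell^2/2}\le C\eps$.

For iii), \eqref{barb} gives $\dd\langle I^g\rangle_s\le L\,\dd s$. Hence $\Esb_\nu(Z^g_s)^2\le e^{Ls}\le C$. We conclude by applying It\^o's isometry to $Z^g_s-1=\int_0^sZ^g\,\dd I^g$ and then to $Z^g_s-1-I^g_s=\int_0^s(Z^g-1)\,\dd I^g$.
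\end{proof}

\section{Construction of the limit}\label{sec:limit}

\subsection{Strategy of proof of Theorem \ref{thm1}}

We compare two kernels $g,\tilde g\in\K_\eps$. The difference $b^g-b^{\tilde g}$ is not small, so Girsanov's theorem does not make the two path laws close. We therefore observe the processes only along a grid of mesh $h$, where $h$ is a small power of $\eps$.

Over one step, each transition kernel has a density $1+O(L\sqrt h)$ with respect to that of super-Brownian motion. The terms of first order in the two densities nearly coincide, because the two rates have nearly the same Palm means. As a result, the squared Hellinger distance between the kernels is at most $Lh^{3/2}$. These errors add up along the grid, to a total of $L\sqrt h$. Since both kernels are started from the same state at each step, we never need to know how an error propagates.

\subsection{Comparison along a time grid}

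For probability measures $\pi$ and $\tilde\pi$, let $\mathcal H^2(\pi,\tilde\pi)=\int(\sqrt{\dd\pi}-\sqrt{\dd\tilde\pi})^2$. Their total variation distance is at most $\mathcal H(\pi,\tilde\pi)$. We set
\[
a:=\frac1{12k+10},\qquad\gamma:=\frac a5.
\]
The following result is proved in Section \ref{sec:kernels}.

\begin{proposition}[{\bf Consistency of the transition kernels}]\label{prop:step}
Let $g,\tilde g\in\K_\eps$ and $h=\eps^a$. If $\|\nu\|_\eps\le\Lambda_\eps$ and $0<t\le h$, then
\[
\mathcal H^2\big(\bar\P^g_\nu(X_t\in\cdot),\ \bar\P^{\tilde g}_\nu(X_t\in\cdot)\big)\le L\,h^{3/2}.
\]
\end{proposition}

\begin{corollary}\label{cor:TV}
For each $m$ there is $C$ such that the following holds. If $\eps'\le\eps$, $g\in\{\rho_\eps,\tilde\rho_\eps\}$, $\tilde g\in\{\rho_{\eps'},\tilde\rho_{\eps'}\}$ and $t_1,\dots,t_m\in[0,T]$, then the laws of $(X_{t_1},\dots,X_{t_m})$ under $\P^g_\mu$ and $\P^{\tilde g}_\mu$ are at total variation distance at most $C\eps^\gamma$.
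\end{corollary}

\begin{proof}
It is enough to treat $g,\tilde g\in\K_\eps$, since we can then sum over the scales $2^{-i}\eps$. Choose $0=s_0<\dots<s_n=T$, with mesh at most $h$, containing all the $t_j$, and such that $n\le T/h+m+1$.

Let $Y^g$ be the Markov chain, started at $\mu$, which moves as follows at step $i$. From a state $\nu$ with $\|\nu\|_\eps\le\Lambda_\eps$, it moves according to $\bar\P^g_\nu(X_{s_{i+1}-s_i}\in\cdot)$. From any other state it does not move. By Lemma \ref{lem:trunc} i), the law of $Y^g$ is within $Ce^{-\ell^2}$, in total variation, of the law of $(X_{s_i})_{i\le n}$ under $\P^g_\mu$.

By Proposition \ref{prop:step}, the affinity $\int\sqrt{\dd\pi\,\dd\tilde\pi}=1-\mathcal H^2/2$ between the transition kernels of $Y^g$ and $Y^{\tilde g}$ is at least $1-Lh^{3/2}$, from every state. Integrating out the coordinates one by one, beginning with the last, we see that the affinity between the laws of the two chains is at least $1-nLh^{3/2}$. Their total variation distance is thus at most $Lh^{1/4}\le C\eps^\gamma$.
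\end{proof}

This comparison makes the a priori bounds uniform in $\eps$.

\begin{corollary}\label{cor:moments}
For all $\eps$ and $\delta$, all $t\le T$ and each fixed $p\ge1$,
\[
\P^\eps_\mu\big(\|X_t\|_\delta>\Lambda_\delta\big)\le C\delta^\gamma\qquad\mbox{and}\qquad\E^\eps_\mu\|X_t\|_\delta^p\le L_\delta.
\]
\end{corollary}

\begin{proof}
If $\delta\le\eps$, the first bound follows from Proposition \ref{prop:apriori}. If $\delta>\eps$, it follows from the same proposition for $\P^\delta_\mu$, and from Corollary \ref{cor:TV}. Applying it at scale $\delta^N$, and using $\|\cdot\|_\delta\le\|\cdot\|_{\delta^N}$, we get $\P^\eps_\mu(\|X_t\|_\delta>N^q\Lambda_\delta)\le C3^{-N\gamma}$ for all $N\ge1$. The moment bound follows.
\end{proof}

The second consistency result is proved in Section \ref{sec:drifts}.

\begin{proposition}[{\bf Consistency of the drifts}]\label{prop:drift}
There is $\gamma'\in(0,1)$ such that the following holds. If $\eps\le\delta'\le\delta$, $g\in\{\rho_\delta,\tilde\rho_\delta\}$, $\tilde g\in\{\rho_{\delta'},\tilde\rho_{\delta'}\}$ and $t\le T$, then for all bounded continuous $\phi$,
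\[
\big\|A^g_t(\phi)-A^{\tilde g}_t(\phi)\big\|_{L^4(\P^\eps_\mu)}\le C\,\delta^{\gamma'}\|\phi\|_\infty.
\]
\end{proposition}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We abbreviate $A^{\rho_\delta}$ to $A^\delta$.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Corollary \ref{cor:TV}, the finite-dimensional laws of $\P^\eps_\mu$ converge in total variation, at the rate stated in i), to limits which do not depend on the mollifier. These limits are absolutely continuous with respect to the finite-dimensional laws of $\Psb_\mu$, by Proposition \ref{prop:reg}. It remains to prove tightness and iii).

Let $\|\phi\|_{C_b^2}\le1$, and let $s<t\le T$ with $t-s\le1/3$. By \eqref{bbounds} and Corollary \ref{cor:moments},
\[
\|A^\delta_t(\phi)-A^\delta_s(\phi)\|_{L^4(\P^\eps_\mu)}\le L_\delta\,(t-s)\qquad\mbox{for every }\delta.
\]
We use this with $\delta=\max\{\eps,(t-s)^{1/\gamma'}\}$, together with Proposition \ref{prop:drift} in the case $\delta>\eps$. This yields
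\begin{equation}\label{Aincr}
\|A^\eps_t(\phi)-A^\eps_s(\phi)\|_{L^4(\P^\eps_\mu)}\le C\,(t-s)\log^C\frac1{t-s}.
\end{equation}
Corollary \ref{cor:moments} with $\delta=1/3$ bounds all moments of $|X_t|$, uniformly in $\eps$ and $t\le T$. Hence \eqref{MP}, \eqref{Aincr} and the Burkholder--Davis--Gundy inequality give
\[
\E^\eps_\mu|X_t(\phi)-X_s(\phi)|^4\le C\,(t-s)^2.
\]
By Kolmogorov's criterion, the processes $X(\phi)$ are tight, and they have a modulus of continuity in probability which is uniform in $\eps$ and $\phi$.

Take $\eps_n\to0$ and smooth functions $\I_{\{|x|\ge2R\}}\le\phi_R\le\I_{\{|x|\ge R\}}$, bounded in $C_b^2$ for $R\ge1$. For fixed $t$, the laws of $X_t$ under $\P^{\eps_n}_\mu$ converge. Therefore $X_t(\phi_R)\to0$ in probability as $R\to\infty$, uniformly in $n$. By the uniform modulus of continuity, the same is true of $\sup_{t\le T}X_t(\phi_R)$. These are the two conditions of Jakubowski's criterion \cite[Theorem II.4.1]{Per}. As $T$ is arbitrary, $\P^\eps_\mu$ converges weakly on $\Omega$.

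We turn to iii). By ii), $X_t$ has compact support $\P_\mu$-a.s. The first bound of Corollary \ref{cor:moments} passes to the limit, so the Borel--Cantelli lemma along $\delta=2^{-n}$ shows that $X_t$ is tame. Finally, let $\Psi$ be a bounded Borel function of finitely many values of $X$ in $[0,t]$, and let $F$ be bounded and Borel on $\M$. Then
\[
\E^\eps_\mu\big[\Psi\,F(X_{t+s})\big]=\E^\eps_\mu\big[\Psi\,\E^\eps_{X_t}F(X_s)\big].
\]
By i), the outer expectations can be replaced by $\E_\mu$, with errors tending to $0$. Again by i), $\E^\eps_\nu F(X_s)\to\E_\nu F(X_s)$ for every tame $\nu$. Dominated convergence gives the Markov property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For fixed $g$, the variable $A^g_t(\phi)$ is a continuous function on $\Omega$. By weak convergence and Fatou's lemma, the bound of Proposition \ref{prop:drift} therefore holds under $\P_\mu$, for all $\delta'\le\delta$. This proves the convergence in $L^4(\P_\mu)$ and the independence of the mollifier. In the same way, \eqref{Aincr} and Proposition \ref{prop:drift} imply that $A(\phi)$ satisfies the bound \eqref{Aincr} under $\P_\mu$. So it has a continuous version, and its quadratic variation vanishes.

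Define the continuous functionals
\[
M^\delta_t:=X_t(\phi)-\mu(\phi)-\int_0^tX_s(\tfrac12\Delta\phi)\,\dd s-A^\delta_t(\phi),\qquad N^\delta_t:=(M_t^\delta)^2-2\int_0^tX_s(\phi^2)\,\dd s.
\]
Under $\P^\eps_\mu$, the processes $M^\eps$ and $N^\eps$ are martingales, and $M^\eps_t$ is bounded in $L^4$ uniformly in $\eps$. Let $s<t\le T$, and let $\Psi$ be bounded, continuous and $\F_s$-measurable. For $\eps\le\delta$, Proposition \ref{prop:drift} gives
\[
\big|\E^\eps_\mu[\Psi\,(M^\delta_t-M^\delta_s)]\big|+\big|\E^\eps_\mu[\Psi\,(N^\delta_t-N^\delta_s)]\big|\le C\delta^{\gamma'}.
\]
The variables inside these expectations are bounded in $L^2(\P^\eps_\mu)$, uniformly in $\eps\le\delta$. We can thus let $\eps\to0$, and then $\delta\to0$. The limits of $M^\delta$ and $N^\delta$ are therefore $\P_\mu$-martingales, which is the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

Let $\mu_\lambda$ be $\lambda$ times Lebesgue measure on $[0,1]^2$, where $\lambda$ ranges over a finite set of non-negative integers, and set $\Phi_t(\lambda)=\E_{\mu_\lambda}e^{-|X_t|}$. We let $t\to0$ and take $\eps=t^N$ and $g=\rho_\eps$, with $N\ge2/\gamma$ fixed. In particular, $L$ is polylogarithmic in $1/t$.

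By Theorem \ref{thm1} i) and Lemma \ref{lem:trunc} i), $\Phi_t(\lambda)=\bar\E^g_{\mu_\lambda}e^{-|X_t|}+O(t^2)$. With $v_r=1/(1+r)$, It\^o's formula gives
\[
\bar\E^g_{\mu_\lambda}e^{-|X_t|}=e^{-\lambda v_t}-\int_0^t\bar\E^g_{\mu_\lambda}\Big[v_{t-s}\,e^{-v_{t-s}|X_s|}\,X_s\big(\bar b^g(X_s,\cdot)\big)\Big]\,\dd s.
\]
The variable in brackets is bounded by $L$, by \eqref{barb}. We now make three replacements, each of which changes the integrand by $O(L\sqrt t)$. First we replace $\bar\E^g$ by $\Esb$, using Lemma \ref{lem:trunc} iii). Next we replace $v_{t-s}e^{-v_{t-s}|X_s|}$ by $e^{-\lambda}$, since $|X_s|$ has mean $\lambda$ and variance $2\lambda s$. Last we replace $\bar b^g$ by $b^g$, using Lemma \ref{lem:trunc} ii). Taking logarithms, we obtain
\begin{equation}\label{expansion}
-\log\Phi_t(\lambda)=\frac\lambda{1+t}+J_t(\lambda)+O(Lt^{3/2}),\qquad J_t(\lambda):=\int_0^t\Esb_{\mu_\lambda}X_s\big(b^g(X_s,\cdot)\big)\,\dd s,
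\end{equation}
where we used that $J_t(\lambda)=O(Lt)$.

By \eqref{palmQ}, the contribution of $a_jQ^g_j$ to $J_t$ is a polynomial in $\lambda$ of degree at most $j+1$. Its coefficient of $\lambda^{j+1}$ is
\[
a_j\int_0^t\!\!\int\mu_1\big(p_s(\cdot-x)\big)\,\mu_1\big((p_s*g)(\cdot-x)\big)^j\,\dd x\,\dd s=a_j\,t\,(1+o(1)).
\]
Hence the finite difference of order $k+1$ of $-\log\Phi_t$, at the points $0,\dots,k+1$, is equivalent to $(k+1)!\,a_kt$ and does not vanish for small $t$. The branching property would make $\log\Phi_t$ linear on these points. Since $k+1\ge2$, that property fails.

Now let $\tilde P\ne P$ satisfy {\bf (H)}, and let $P-\tilde P$ have degree $j\ge0$ and leading coefficient $d\ne0$. Take $N$ large enough for both polynomials, and subtract the two expansions \eqref{expansion}. The finite difference of order $j+1$ of $\log\tilde\Phi_t-\log\Phi_t$ is then equivalent to $(j+1)!\,d\,t$. So $\Phi_t\ne\tilde\Phi_t$ for small $t$.\qed

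\section{Consistency of the transition kernels}\label{sec:kernels}

\subsection{Some auxiliary results}

A change in the growth rate at $x$ amounts to adding or removing clusters rooted at $x$. For a Borel function $F$ on $\M$ with $|F|\le1$, the effect of one such cluster, after a time $r>0$, is measured by
\[
D_rF(\nu,x):=\int\mathbf R_r(x,\dd\eta)\ \Esb_\nu\big[F(X_r+\eta)-F(X_r)\big].
\]

\begin{lemma}\label{lem:D}
The following properties hold.
\begin{itemize}
\item[i)] $|D_rF|\le2/r$, and $|D_rF(\nu+\eta,x)-D_rF(\nu,x)|\le4|\eta|/r^2$.
\item[ii)] If $\beta$ is bounded, $I$ is as in \eqref{girsanov} and $0\le t'<t$, then
\[
\Esb_\nu\big[F(X_t)\,I_{t'}\big]=\int_0^{t'}\Esb_\nu X_s\big(\beta(X_s,\cdot)\,D_{t-s}F(X_s,\cdot)\big)\,\dd s.
\]
\item[iii)] Let $0<\tau\le1$ and $\phi(x)=\Esb_\nu D_rF(X_\tau,x)$. Then
\[
\Esb_\nu\int\big|D_rF(X_\tau,x)-\phi(x)\big|\,X_\tau(\dd x)\le C\,r^{-2}\sqrt\tau\,(1+|\nu|)^{3/2}.
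\]
\end{itemize}
\end{lemma}

\begin{proof}
i) The first bound follows from \eqref{cluster}. By the branching property, adding $\eta$ to the initial state adds to $X_r$ an independent measure, which is non-zero with probability at most $|\eta|/r$. This gives the second bound.

ii) Suppose first that $F(\omega)=e^{-\omega(f)}$ with $0\le f\in C_c^\infty(\R^2)$. Then $D_rF(\nu,x)=-v_r(x)e^{-\nu(v_r)}$, and It\^o's formula for $e^{-X_s(v_{t-s})}$ reads
\[
F(X_t)=\Esb_\nu F(X_t)+\int_0^t\!\!\int D_{t-s}F(X_s,x)\,M(\dd s,\dd x).
\]
The formula follows by taking the covariance with $I_{t'}$. Both of its sides are linear in $F$ and, since $t'<t$, continuous under bounded pointwise convergence. The functional monotone class theorem extends it to all bounded Borel $F$.

iii) We apply two standard results (see \cite{LP}) to the Poisson measure of clusters which make up $X_\tau$. The Poincar\'e inequality, with i) and \eqref{cluster}, gives for every $x$
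\[
\operatorname{Var}\big(D_rF(X_\tau,x)\big)\le\int\nu(\dd y)\int\mathbf R_\tau(y,\dd\eta)\,\frac{16|\eta|^2}{r^4}=\frac{32\,\tau|\nu|}{r^4}.
\]
By the Mecke formula, the expectation in the statement equals
\[
\int\nu(\dd y)\int\mathbf R_\tau(y,\dd\eta)\int\eta(\dd x)\ \Esb_\nu\big|D_rF(X_\tau+\eta,x)-\phi(x)\big|.
\]
The inner expectation is at most $r^{-2}\big(4|\eta|+\sqrt{32\tau|\nu|}\big)$. Using \eqref{cluster} once more, the whole is at most $r^{-2}\big(8\tau|\nu|+6\sqrt\tau\,|\nu|^{3/2}\big)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Expectations and norms in this proof refer to $\Psb_\nu$. The two laws to be compared have densities
\[
f=\Esb_\nu[Z^g_t\mid X_t]\qquad\mbox{and}\qquad\tilde f=\Esb_\nu[Z^{\tilde g}_t\mid X_t]
\]
with respect to the law of $X_t$. Put $t'=(t-h^2)^+$. By \eqref{barb}, $\|I^g_t-I^g_{t'}\|_2\le Lh$, and similarly for $\tilde g$. Together with Lemma \ref{lem:trunc} iii), this shows that
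\[
f-\tilde f=B+B',\qquad B:=\Esb_\nu\big[I^g_{t'}-I^{\tilde g}_{t'}\mid X_t\big],\qquad\|B'\|_2\le Lh,
\]
and that $\|f-1\|_2+\|\tilde f-1\|_2\le L\sqrt h$.

Write $(\sqrt f-\sqrt{\tilde f})^2=|f-\tilde f|\,\chi$, where $\chi=|\sqrt f-\sqrt{\tilde f}|/(\sqrt f+\sqrt{\tilde f})$ and $0/0=0$. Clearly $\chi\le1$. Distinguishing whether or not $\max\{f,\tilde f\}\ge1/2$, we also see that $\chi\le2(|f-1|+|\tilde f-1|)$. The squared Hellinger distance is therefore at most
\begin{equation}\label{hell}
\|B\|_1+\|B'\|_2\,\|\chi\|_2\le\|B\|_1+Lh^{3/2}.
\end{equation}

It remains to estimate $\|B\|_1$, and we may assume that $t'>0$. By Lemma \ref{lem:D} ii),
\[
\|B\|_1=\sup_{|F|\le1}\int_0^{t'}\Theta_s\,\dd s,\qquad\Theta_s:=\Esb_\nu X_s\big((\bar b^g-\bar b^{\tilde g})(X_s,\cdot)\,D_{t-s}F(X_s,\cdot)\big).
\]
For $s\le t'$ we have $t-s\ge h^2$, so $|D_{t-s}F|\le2h^{-2}$. Set $\tau=h^{12}$. By \eqref{barb}, the times $s\le\tau$ contribute at most $L\tau h^{-2}\le Lh^2$.

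For $\tau<s\le t'$, we freeze the test function at time $s-\tau$. That is, we introduce
\[
\phi(x):=\Esb_\nu\big[D_{t-s}F(X_s,x)\mid\F_{s-\tau}\big],
\]
which is a measurable function of $(X_{s-\tau},x)$, bounded by $2h^{-2}$. We then estimate $\Theta_s$ in three steps.
\begin{itemize}
\item Replacing $D_{t-s}F(X_s,\cdot)$ by $\phi$ changes $\Theta_s$ by at most $Lh^{-4}\sqrt\tau=Lh^2$. This follows from Lemma \ref{lem:D} iii), applied conditionally on $\F_{s-\tau}$, and from \eqref{freetail} and \eqref{barb}.
\item Replacing next $\bar b^g-\bar b^{\tilde g}$ by $b^g-b^{\tilde g}$ changes it by at most $Ch^{-2}\eps\le Ch^2$, by Lemma \ref{lem:trunc} ii).
\item What is left is $\Esb_\nu X_s\big(\phi\,(b^g-b^{\tilde g})(X_s,\cdot)\big)$. Condition on $\F_{s-\tau}$ and apply \eqref{palmdiff} at time $\tau$. By \eqref{freetail}, this term is at most $Lh^{-2}\eps\,\tau^{-k-1/2}$ in absolute value, which equals $Lh^2$ because $\eps=h^{12k+10}$.
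\end{itemize}
Hence $\|B\|_1\le Lh^2$, and the result follows from \eqref{hell}.\qed

\section{Consistency of the drifts}\label{sec:drifts}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Summing over the scales $2^{-i}\delta\ge\delta'$, we reduce to the case $g,\tilde g\in\K_\delta$ and $\eps\le\delta$. We also assume $\|\phi\|_\infty\le1$. In this proof $\ell$, $L$, $\Lambda$, $\bar\Lambda$ and the truncations all refer to the scale $\delta$. Set
\[
G(\nu)=\nu\big(\phi\,(b^g-b^{\tilde g})(\nu,\cdot)\big),\qquad\bar G(\nu)=G(\nu)\,\I_{\{\|\nu\|_\delta\le\bar\Lambda\}}.
\]
Then $|\bar G|\le L$. By \eqref{bbounds} and Corollary \ref{cor:moments}, each moment of $G(X_s)$ under $\P^\eps_\mu$ is at most $L$.

We estimate the correlation between two times $s<s'\le T$. Corollary \ref{cor:moments} and the Cauchy--Schwarz inequality allow us to replace $G$ by $\bar G$. Corollary \ref{cor:TV} and Lemma \ref{lem:trunc} i) then allow us to replace $\P^\eps_\mu$ by the truncated law $\bar\P^\delta_\mu$ with kernel $\rho_\delta$. Thus
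\begin{equation}\label{corr}
\E^\eps_\mu\big[G(X_s)G(X_{s'})\big]=\bar\E^\delta_\mu\big[\bar G(X_s)\bar G(X_{s'})\big]+O(L\delta^{\gamma/2}).
\end{equation}
Let $\tau=\delta^{1/(k+1)}$, and suppose that $\|\nu\|_\delta\le\Lambda$. Using in turn parts iii) and ii) of Lemma \ref{lem:trunc}, and then \eqref{palmdiff}, we get
\[
\big|\bar\E^\delta_\nu\bar G(X_\tau)\big|\le L\sqrt\tau+C\delta+L\,\delta\,\tau^{-k-1/2}\le L\sqrt\tau.
\]
If $s'-s\ge\tau$, we apply this at time $s'-\tau$ by the Markov property. The event $\{\|X_{s'-\tau}\|_\delta>\Lambda\}$ has probability at most $Ce^{-\ell^2}$ under $\bar\P^\delta_\mu$. So the expectation on the right-hand side of \eqref{corr} is $O(L\sqrt\tau)$. If $s'-s<\tau$, it is $O(L)$.

We now integrate over $s$ and $s'$. Since $\sqrt\tau\le\delta^{\gamma/2}$, we obtain
\[
\E^\eps_\mu\Big(\int_0^tG(X_s)\,\dd s\Big)^2\le L\,\delta^{\gamma/2}.
\]
The same integral has norm at most $L$ in $L^8(\P^\eps_\mu)$. By the inequality $\|\cdot\|_4\le\|\cdot\|_2^{1/3}\|\cdot\|_8^{2/3}$, its norm in $L^4(\P^\eps_\mu)$ is at most $L\delta^{\gamma/12}$. The statement holds with $\gamma'=\gamma/13$.
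\end{proof}

\appendix

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:VW}}\label{app:VW}

Set $r(t)=\sqrt{t+\eps^2}$. We use the two norms
\[
|f|^W_t=\int\Big(1+\frac{|y|}{r(t)}\Big)|f(y)|\,\dd y,\qquad|f|^V_t=|f|^W_t+r(t)^2\|f\|_\infty,
\]
and we write $|f|_t$ in statements which hold for both. We claim that, for $0\le s\le t\le1$,
\begin{align}
|f_1f_2|_t&\le r(t)^{-2}\,|f_1|^V_t\,|f_2|_t,\label{A1}\\
|p_{t-s}*f|_t&\le C\,|f|_s,\label{A2}\\
|p_{t-s}*f|_t&\le C\,\frac{r(s)}{r(t)}\,|f|_s\qquad\mbox{if }\textstyle\int f=0.\label{A3}
\end{align}
The first bound is immediate. For the second, put $\sigma=t-s$. The integral part is controlled because $r(s)\le r(t)$ and $\sqrt\sigma\le r(t)$. For the supremum, we write $r(t)^2=r(s)^2+\sigma$ and use $\|p_\sigma*f\|_\infty\le\min\{\|f\|_\infty,\|f\|_1/\sigma\}$.

If $\sigma<r(s)^2$, then \eqref{A3} follows from \eqref{A2}. Otherwise $\sigma\ge r(t)^2/2$. We then write $p_\sigma*f(y)=\int\Delta_{y'}(y)f(y')\,\dd y'$, where $\Delta_{y'}(y)=p_\sigma(y-y')-p_\sigma(y)$. One has
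\[
\|\Delta_{y'}\|_1\le\frac{C|y'|}{\sqrt\sigma},\qquad\int|y|\,|\Delta_{y'}(y)|\,\dd y\le C|y'|,\qquad\|\Delta_{y'}\|_\infty\le\frac{C|y'|}{\sigma^{3/2}}.
\]
Since $\int|y'||f(y')|\,\dd y'\le r(s)|f|_s$, this proves \eqref{A3}.

Let $Y$ be one of the functions $V_n$, measured in the norm $|\cdot|^V$, or one of the functions $W_n$, measured in the norm $|\cdot|^W$. We show by induction, first for the $V_n$ and then for the $W_n$, that
\begin{equation}\label{A4}
|Y(t)|_t\le L,\qquad|Y(t)-\tilde Y(t)|_t\le L\eps/r(t).
\end{equation}
These bounds imply those stated for $V_n$ and $W_n$.

Let $e(t)$ denote $V_1(t)=p_t*g$ in the first case and $W_0(t)=p_t$ in the second. By \eqref{kernel}, \eqref{A2} and \eqref{A3}, we have $|e(t)|_t\le C$ and $|e(t)-\tilde e(t)|_t\le C\eps/r(t)$. This starts the induction.

Any later coefficient $Y$ solves the heat equation with source
\[
S=\sum_{i=1}^{n-1}V_iV_{n-i}\qquad\mbox{or}\qquad S=2\sum_{i=1}^nV_iW_{n-i}.
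\]
Let $m(s)=\int S(s,y)\,\dd y$. By \eqref{normalization}, the corresponding constant $z_n$ or $\alpha_n$ equals $-\int_0^1m(s)\,\dd s$. Since $p_{t-s}*e(s)=e(t)$, Duhamel's formula can be written
\begin{equation}\label{A5}
Y(t)=\int_0^tp_{t-s}*\big(S(s)-m(s)e(s)\big)\,\dd s-e(t)\int_t^1m(s)\,\dd s.
\end{equation}
By \eqref{A1} and the induction hypothesis,
\[
|m(s)|\le|S(s)|_s\le L\,r(s)^{-2},\qquad|m(s)-\tilde m(s)|\le|S(s)-\tilde S(s)|_s\le L\,\eps\,r(s)^{-3}.
\]
As $\int_0^1r(s)^{-2}\,\dd s\le C\ell$, we obtain the bound on $z_n$ or $\alpha_n$ and, by \eqref{A2}, the first bound in \eqref{A4}.

The function $(S-me)-(\tilde S-\tilde m\tilde e)$, at time $s$, has integral zero and norm at most $L\eps r(s)^{-3}$. Subtracting the two identities \eqref{A5} and using \eqref{A3}, we therefore get
\[
|Y(t)-\tilde Y(t)|_t\le\frac{L\eps}{r(t)}\int_0^1\frac{\dd s}{r(s)^2}+L\eps\int_t^1\frac{\dd s}{r(s)^3}\le\frac{L\eps}{r(t)}.
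\]
This completes the induction.\qed

\subsection{Proof of Lemma \ref{lem:local}}\label{app:local}

Write $\ell=\ell_\delta$, and let $m$ solve
\[
m'(s)=Km(s)+\frac{m(s)^2}{2\pi(s+\delta^2)},\qquad m(0)=\frac1{4\ell}.
\]
For $s\le1/K\le1$, we have
\[
\frac1{m(s)}=e^{-Ks}\Big(4\ell-\int_0^s\frac{e^{Kr}\,\dd r}{2\pi(r+\delta^2)}\Big)\ge\frac{3\ell}e\ge1.
\]
So $1/(4\ell)\le m\le1$ on $[0,t]$. Since $p_r\le1/(2\pi r)$, the function $\psi^x_s(y)=m(s)\,p_{s+\delta^2}(y-x)$ satisfies $\partial_s\psi^x\ge\frac12\Delta\psi^x+K\psi^x+(\psi^x)^2$. By It\^o's formula,
\[
Y^x_s:=\exp\big(X_s(\psi^x_{t-s})\big)-1,\qquad0\le s\le t,
\]
is a non-negative supermartingale. Its initial value satisfies $Y_0^x\le e^{n_0}(p_{t+\delta^2}*\nu)(x)$, and hence
\[
\sum_{x\in\delta\mathbb Z^2}Y^x_0\le C\delta^{-2}|\nu|\,e^{n_0}.
\]
We apply the maximal inequality to each $Y^x$ and sum over $x$. Outside an event of probability $C\delta^{-2}|\nu|e^{-\lambda}$, we then have $X_s(\psi^x_{t-s})\le n_0+\lambda$ for all $s\le t$ and all $x\in\delta\mathbb Z^2$.

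If $t-s\le\delta^2$, then $\psi^x_{t-s}\ge p_{\delta^2}(\cdot-x)/(8\ell)$. This gives the required bound at the points of $\delta\mathbb Z^2$. Finally, for any $x'\in\R^2$, the function $p_{\delta^2}(\cdot-x')$ is at most $e$ times the sum of the functions $p_{\delta^2}(\cdot-x)$ over the four corners $x$ of a lattice square containing $x'$. The bound therefore extends to all of $\R^2$.\qed

\end{document}
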